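\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ov}{\overline}

\title{Classifying torsors of all tori with Galois cohomology}
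\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the chromatic Fourier transform, we show that the torsors of every algebraic torus in characteristic zero are classified by cohomological invariants with coefficients in $\Q/\Z(j)$.
Brauer groups suffice only for retract rational tori, and the degree three pairing of Blinstein and Merkurjev can have a kernel.
More generally, the cup product pairing of Tate duality is non-degenerate on $H^2$ over any field of characteristic zero, provided the dual class may be taken over an extension field.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $T$ be an algebraic torus over a field $k$ of characteristic zero.
Its torsors over an extension $L/k$ form the group $H^1(L,T)$.
This paper constructs, for every $T$, embeddings
\begin{equation} \label{eq:main}
H^1(L,T) \hookrightarrow H^d\bigl(L(Y),\Q/\Z(d-1)\bigr)
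\end{equation}
that are functorial in $L$.
Here $Y$ is a smooth $k$-variety, possibly disconnected, and $L(Y)$ is the product of the function fields of the components of $Y_L$.
The coefficients on the right do not depend on $T$.

When $d=2$ and $Y$ is finite over $k$, the target is a product of Brauer groups.
Blunk \cite{Blunk} found such an embedding for the tori of del Pezzo surfaces of degree $6$, and the limits of his method were determined in \cite{BDLM}.

\begin{theorem}[Ballard, Duncan, Lamarche, McFaddin]
An embedding \eqref{eq:main} with $d=2$ and $Y$ finite over $k$ exists exactly when $T$ is retract rational.
\end{theorem}

For these tori, Duncan and Singh \cite{DS} describe the image using Mackey functors; see also \cite{Singh}.
For the remaining tori, the strongest earlier result we know is in \cite[Theorems B and 4.7]{BM}.
Let $T^\circ$ denote the dual torus.

\begin{theorem}[Blinstein, Merkurjev] \label{thm:BM}
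The classes $x\in H^1(k,T)$ such that $x\cup y=0$ in $H^3(F,\Q/\Z(2))$ for all $F/k$ and all $y\in H^1(F,T^\circ)$ form a group isomorphic to $\CH^2(BT^\circ)_{\mathrm{tors}}$.
This group is finite and killed by $2$.
\end{theorem}

Thus $d=3$ suffices for torsors of odd order.
Blinstein and Merkurjev asked whether their kernel always vanishes, which would have given \eqref{eq:main} for all tori.
Merkurjev \cite{Mer} proved this in many cases, but Scavia \cite{Sca} found a counterexample.
Demarche and Long \cite{DL} have exact sequences for the invariants of degrees $4$ and $5$, but we know of no earlier result showing that the torsors in the kernel are detected in any degree.
Our first theorem shows that they always are.

\begin{theorem}[Classification] \label{thm:class}
Let $T$ be a torus over a field $k$ of characteristic zero, and let $d\ge3$ satisfy $2^{d-1}>\dim T+1$.
There exist a smooth $k$-variety $Y$ and homomorphisms \eqref{eq:main} that are functorial and injective for all field extensions $L/k$.
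\end{theorem}

The invariants are cup products, and they are not special to tori.
Over a local field, Tate duality detects every class with coefficients in a finite module by a class with coefficients in the dual module.
In degree two, this remains true over an arbitrary field if we may extend the field.

\begin{theorem}[Duality] \label{thm:dual}
Let $A$ be a finite Galois module, killed by $N$, over a field $k$ of characteristic zero.
Let $n\ge1$ satisfy $2^{n+1}>|A|+1$, and put $A^\vee=\Hom(A,\mu_N^{\otimes(n+1)})$.
There exist a smooth $k$-variety $Y$ and a class $y\in H^n(Y,A^\vee)$ such that
\[
H^2(L,A)\to H^{n+2}\bigl(L(Y),\mu_N^{\otimes(n+1)}\bigr),\qquad x\mapsto x\cup y,
\]
is injective for all field extensions $L/k$.
\end{theorem}

Both results follow from a criterion that holds in every degree.

\begin{theorem}[Detection] \label{thm:detect}
Let $k$ be a field of characteristic zero, let $N>1$ be a power of a prime $p$, and let $A$ be a finite Galois module killed by $N$.
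Let $i\ge2$ and $n\ge1$, and put
\[
h=n+i-1,\qquad \Lambda=\mu_N^{\otimes h},\qquad A^\vee=\Hom(A,\Lambda).
\]
There exist a smooth $k$-variety $Y$ and a class $y\in H^n(Y,A^\vee)$ with the following property.

Let $L/k$ be an extension that can be embedded in $\C$, and let $x\in H^i(L,A)$ satisfy $x\cup y=0$ in $H^{h+1}(L(Y),\Lambda)$.
Let $X$ be a smooth projective $L$-variety that has a point over every extension of $L$ over which $x$ vanishes.
If $\dim X<p^h-1$, then $X$ has a closed point of degree prime to $p$.
\end{theorem}

The proof uses Morava K-theory of height $h$, in which one can integrate over spaces with finite homotopy groups \cite{HL}.
The trivializations of $x$ form a twisted Eilenberg--MacLane space, and the possible classes $y$ form another.
The cup product makes these two spaces Fourier dual.
If $x\cup y$ vanishes generically, we construct a class on the second space from algebraic cycles, and its Fourier transform has non-zero integral.
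This produces a variety mapping to $X$ with non-zero Morava genus.
When $h$ is large compared with $\dim X$, only a point of degree prime to $p$ can account for it.

Several ideas are borrowed.
The use of wreath products to make cardinalities invertible is due to Carmeli, Schlank and Yanovski \cite{CSY}.
Our treatment of integration along $BC_p$ follows Strickland's description of the duality for finite groups \cite{Str}.
The link between height $h$ and Galois cohomology of degree $h+1$ appears in work of Lavrenov and Sechin \cite{LS}.
For $p=2$, results of Colliot-Th\'el\`ene--Levine and Hoffmann--Izhboldin, as used by Vishik \cite{Vis}, show that a projective variety without points of odd degree splits a non-zero symbol over some extension.
That symbol depends on a choice of equations, so it does not give an invariant of torsors.

\smallskip

Section~\ref{sec:morava} collects the homotopy theory that we need.
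In Section~\ref{sec:algebraic}, we define algebraic classes and show that integration preserves them.
In Section~\ref{sec:point}, we build algebraic classes from the generic vanishing of a cohomology class.
Theorem~\ref{thm:detect} is proved in Section~\ref{sec:detect}, and Theorems~\ref{thm:class} and~\ref{thm:dual} in Section~\ref{sec:class}.
Section~\ref{sec:examples} returns to Scavia's torus, gives an application to $R$-equivalence, and records what remains open.

\section{Morava K-theory}
\label{sec:morava}

Fix a prime $p$ and an integer $h\ge2$, and put $q=p^h$ and $\kappa=\ov{\mathbb F}_p$.
Let $\EE$ be the Lubin--Tate spectrum of the Honda formal group law of height $h$ over $\kappa$.
Let $\KK$ be its residue field, the $2$-periodic Morava K-theory, with the structure of an associative $\EE$-algebra \cite{Ang}.
We use periodicity to place all even classes in degree $0$.
We choose the complex orientation so that the formal group law of $\KK$ is the Honda law. Thus
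\begin{equation} \label{eq:honda}
[p](t)=t^q,\qquad s+_Ft\equiv s+t \pmod{(s,t)^q}.
\end{equation}

The ring $\KK^*(Z)$ need not be commutative, but classes coming from $\EE^0(Z)$ are central.
A class in $\KK^0(Z)$ has a \emph{value} in $\kappa$ at each point of $Z$, and it is a unit if and only if none of its values is zero.
Let $I(Z)\subset\KK^*(Z)$ be the ideal of classes that vanish on every point.

\subsection{Integration}

We call a space \emph{$m$-finite} if it has finitely many components and its homotopy groups are finite $p$-groups that vanish above degree $m$.
It is \emph{$\pi$-finite} if it is $m$-finite for some $m$.
A \emph{groupoid} will mean a $1$-finite space, that is, a finite disjoint union of classifying spaces of finite $p$-groups.
Fibres and fibre products of spaces are taken in the homotopical sense.

\begin{theorem}[{\cite[Theorem 5.2.1]{HL}; see also \cite[\S\S2--3]{CSY}}] \label{thm:ambi}
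A map $f:Z'\to Z$ with $\pi$-finite fibres has a transfer $f_!:\KK^*(Z')\to\KK^*(Z)$, written $\int_{Z'}$ when $Z$ is a point.
\begin{enumerate}
\item Transfers are compatible with composition and base change, satisfy the projection formula, and are the usual ones for finite coverings.
\item Let $\theta$ be a morphism from the local system of left $\KK$-modules $z\mapsto\KK^{f^{-1}(z)}$ on $Z$ to the constant system $\KK$.
There is a class $\tau\in\KK^0(Z')$ such that $\theta$ induces $\varphi\mapsto f_!(\varphi\tau)$ on cohomology, over $Z$ and after every base change.
\item If $Z$ is $\pi$-finite, then $\KK^*(Z)$ has finite rank and $(\varphi,\psi)\mapsto\int_Z\varphi\psi$ is a perfect pairing on $\KK^0(Z)$.
\end{enumerate}
\end{theorem}

Part (2) restates the norm isomorphism between the homology and the cohomology of the fibres.
By (3), products with a $\pi$-finite space $Z$ satisfy the K\"unneth formula.
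Also $I(Z)$ is nilpotent, since $\KK^*(Z)$ embeds in the cohomology of a finite subcomplex.

The \emph{homotopy cardinality} of a $\pi$-finite space is the sum over its components of $\prod_{j\ge1}|\pi_j|^{(-1)^j}$.
Let $|Z|_h$ be the homotopy cardinality of $\Map((S^1)^h,Z)$.
Then $|Z|_h\in\Z_{(p)}$ and
\begin{equation} \label{eq:card}
\int_Z1=|Z|_h \bmod p;
\end{equation}
see \cite{BMCSY}.

\subsection{The Fourier transform}

Let $N$ be a power of $p$, and let $\Lambda$ be a cyclic group of order $N$.
We write $B^jA$ for the Eilenberg--MacLane space $K(A,j)$.

\begin{theorem}[Ravenel--Wilson, Hopkins--Lurie] \label{thm:fourier}
Let $A$ be a finite $\Z/N$-module, and put $A^\vee=\Hom(A,\Lambda)$.
\begin{enumerate}
\item The algebras $\KK_*(B^jA)$ are concentrated in even degrees.
The algebra $\KK_*(B^h\Z/N)$ is generated by the image of the cup product map $(B\Z/N)^h\to B^h\Z/N$.
\item There is a class $P\in\EE^0(B^h\Lambda)$, independent of $A$, with $P(0)=1$ and $P(u+u')=P(u)P(u')$, which has the following property.
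If $j+n=h$ and $a$, $y$ are the fundamental classes of $B^jA$ and $B^nA^\vee$, then slant product with $P(-a\cup y)$ is an isomorphism of algebras
\[
\KK_0(B^jA)\to\KK^0(B^nA^\vee).
\]
\end{enumerate}
\end{theorem}

Here $P(u)$ denotes the pullback of $P$ along a class $u\in H^h(-,\Lambda)$.
For (1), see \cite{RW}, or \cite[\S2]{HL} for all primes.
Part (2) is \cite[Corollary 5.3.26]{HL}, in the form given in \cite{BCSY}, reduced from $\EE$ to $\KK$.
The sign is immaterial.

\begin{lemma} \label{lem:inversion}
Suppose $j,n\ge1$, and put $D=\int_{B^jA}P(-a\cup y)\in\KK^0(B^nA^\vee)$.
If $s\in\KK^0(B^nA^\vee)$ has non-zero value $s(0)$, then $\int Ds\ne0$.
\end{lemma}

\begin{proof}
The class $D$ is the transform of the functional $\nu=\int_{B^jA}\in\KK_0(B^jA)$.
This functional is non-zero by Theorem~\ref{thm:ambi}(3), so $D\neq 0$.
By base change $\nu$ is translation invariant, so $\mu*\nu=\mu(1)\nu$ for every $\mu\in\KK_0(B^jA)$.
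The transform of $\mu$ has value $\mu(1)$.
Hence $Ds=s(0)D$ for all $s$.
In particular $\int Ds=s(0)\int D$, and $\int D\ne0$ because the pairing is perfect.
\end{proof}

\subsection{Wreath products}

The following lemma drives two inductions on $m$.
Its first part is the device of \cite{CSY}.

\begin{lemma} \label{lem:wreath}
Let $W$ be a connected $m$-finite space with $m\ge2$.
There are maps $W'\to W''\to W$, with fibres $Z'\to Z''$ over $W$, such that $W'$, $W''$, $Z'$, $Z''$ are $(m-1)$-finite and
\begin{enumerate}
\item $\int_{Z'}1\ne0$, and
\item the map $\KK^*(Z'')\to\KK^*(Z')$ kills $I(Z'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ be a point of $W$, and define
\[
W_{j+1}=(W_j\times_W\cdots\times_WW_j)_{hC_p},
\]
where $C_p$ permutes the $p$ factors.
The diagonal gives maps $W_j\to W_{j+1}$ over $W$.
The fibres are $Z_0=\Omega W$ and $Z_{j+1}=(Z_j^p)_{hC_p}$.
A fibre product of $(m-1)$-finite spaces over an $m$-finite space is $(m-1)$-finite.
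Since $m-1\ge1$, it follows that all $W_j$ and $Z_j$ are $(m-1)$-finite.

Put $z_j=|Z_j|_h$, a positive element of $\Z_{(p)}$.
The space $\Map((S^1)^h,BC_p)$ consists of $q$ copies of $BC_p$, one for each $C_p$-covering of $(S^1)^h$.
The fibre of $\Map((S^1)^h,Z_{j+1})$ over a covering is the space of maps from its total space to $Z_j$.
This total space consists of $p$ tori for the trivial covering, and of one torus otherwise. So
\[
z_{j+1}=\frac{z_j^p+(q-1)z_j}{p}.
\]
If $p$ divides $z_j$, the valuation of $z_{j+1}$ is one less than that of $z_j$.
Hence some $z_j$ is a unit.
We take $W'=W_j$, and (1) follows from \eqref{eq:card}.

Next we claim that the diagonal $Z_l\to Z_{l+1}$ pulls $I(Z_{l+1})$ back into $I(Z_l)^2$.
Let $Z$ be a component of $Z_l$, and let $\psi$ be the pullback to $Z^p$ of a class in $I(Z_{l+1})$.
The $p$ coordinate axes $Z\to Z^p$ become homotopic in $Z_{l+1}$, so $\psi$ has the same restriction $\psi_1$ to each of them.
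By the K\"unneth formula,
\[
\psi\equiv\operatorname{pr}_1^*\psi_1+\dots+\operatorname{pr}_p^*\psi_1 \pmod{I(Z^p)^2}.
\]
On the diagonal the right side is $p\psi_1=0$, which proves the claim.
Since $I(Z_j)$ is nilpotent, (2) holds with $W''=W_l$ for large $l$.
\end{proof}

\section{Algebraic classes}
\label{sec:algebraic}

In this section and the next, $k$ is a subfield of $\C$ containing $\mu_p$, and $K\subset\C$ is a finite Galois extension of $k$ whose group $G$ is a $p$-group.
Varieties are quasi-projective and may be disconnected.
We fix a smooth projective $k$-variety $X$.

\subsection{Varieties}

Let $\Omega^*$ denote algebraic cobordism \cite{LM}.
For a smooth $k$-variety $V$, let $\Alg_X(V)$ be the $\kappa$-span of the image of
\[
\Omega^*(V\times X)\to\Omega^*(V)\to\KK^0(V(\C)),
\]
where the first map is pushforward and the second is complex realization.
When $X=\Spec k$ we write $\Alg(V)$.
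This is a finite-dimensional commutative algebra containing the Chern classes of vector bundles, and $\Alg_X(V)$ is an ideal in it.
Both are preserved by pullback and by projective pushforward.

\begin{lemma} \label{lem:alg}
Let $V$ be a smooth $k$-variety.
\begin{enumerate}
\item If $V'$ is open in a vector bundle over $V$, then $\Alg_X(V)\to\Alg_X(V')$ is surjective.
\item If $X$ has a point over $k(V)$, then $\Alg_X(V)=\Alg(V)$.
\item If $\dim X<q-1$ and $\Alg_X(\Spec k)\ne0$, then $X$ has a closed point of degree prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from homotopy invariance and localization for $\Omega^*$.

For (2), resolve the closure of the graph of a rational map $V\dashrightarrow X$.
The resolution is projective and birational over $V$, so its class in $\Alg_X(V)$ has value $1$ on every component of $V(\C)$.
This class is therefore a unit of $\Alg(V)$.

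For (3), recall that $\Omega_*(k)$ is the Lazard ring.
By the generalized degree formula \cite[Theorem 4.4.7]{LM}, the module $\Omega_*(X)$ is generated by resolutions of subvarieties of $X$.
By \eqref{eq:honda}, the Lazard ring maps to zero in $\kappa$ in dimensions $1,\dots,q-2$.
So some closed point has non-zero class in $\kappa$, and this class is its degree.
\end{proof}

\subsection{Spaces over $BG$}

Let $\cW$ be a $\pi$-finite space with a map to $BG$, and let $\ov\cW$ be the fibre.
We think of $\cW$ as a $k$-form of $\ov\cW$.
A groupoid $\cP$ over $BG$ defines a stack $\cP_k$, with one component $[\Spec K/\Pi]$ for each component $B\Pi$ of $\cP$.
The complex points of $\cP_k$ have the homotopy type of $\ov\cP$.

\begin{definition}
A \emph{test variety} for $\cW$ consists of a groupoid $\cP\to\cW$, a smooth $k$-variety $V$, and a morphism $V\to\cP_k$.
It determines a map $V(\C)\to\ov\cW$.
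A class in $\KK^0(\ov\cW)$ is \emph{$X$-algebraic} if its pullback to every test variety $V$ lies in $\Alg_X(V)$.
When $X=\Spec k$ we call it \emph{algebraic}.
\end{definition}

The algebraic classes form a subalgebra, in which the $X$-algebraic classes form an ideal.
Both are preserved by pullback along maps over $BG$.
The inverse of an algebraic unit is algebraic, because $\KK^0(\ov\cW)$ is finite-dimensional.

\begin{theorem} \label{thm:integration}
Let $f:\cW'\to\cW$ be a map of $\pi$-finite spaces over $BG$.
If $\varphi\in\KK^0(\ov{\cW'})$ is $X$-algebraic, then so is $f_!\varphi$.
\end{theorem}

\begin{proof}
First suppose that both spaces are groupoids.
Working one component at a time, we may assume that $f$ comes from a homomorphism of $p$-groups $\Pi'\to\Pi$.
Such a homomorphism is a composite of an injection and of surjections with central kernel $C_p$, so we treat these two cases.
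Fix a test variety $V\to[\Spec K/\Pi]$, and let $\widetilde V\to V$ be the corresponding $\Pi$-torsor.

For an injection, the restriction of $f_!\varphi$ to $V$ is the pushforward of the restriction of $\varphi$ along the finite \'etale map $\widetilde V/\Pi'\to V$.
So it lies in $\Alg_X(V)$.

Now let $\Pi'\to\Pi$ be surjective with central kernel $C_p$.
The base change of $f$ to $V$ is a fibration
\[
f:M=\widetilde V(\C)_{h\Pi'}\to V(\C)
\]
with fibre $BC_p$.
We will compare $f_!$ with a projective pushforward.

Let $U$ be the representation of $\Pi'$ over $k$ induced from a faithful character of $C_p$, and let $b=\dim U$.
Since $C_p$ acts by scalars, $\Pi$ acts on the variety of complete flags in $U$.
Let $\operatorname{Fl}\to V$ be the twist of this variety by $\widetilde V$.
Choose a power $Q$ of $p$ with $Q>\dim\operatorname{Fl}$, put $R=qQ$, and define
\[
S=\bigl(\widetilde V\times(U^{\oplus R}\setminus0)\bigr)/\Pi'
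\xrightarrow{\ \iota\ }
\mathbb P=\bigl(\widetilde V\times\mathbb P(U^{\oplus R})\bigr)/\Pi
\xrightarrow{\ \pi\ }V.
\]
Then $S$ is a test variety for $B\Pi'$, and $S(\C)$ maps to $M$ over $V(\C)$.
The bundles $\mathcal O(p)$ and $\mathcal U=U\otimes\mathcal O(1)$ descend to $\mathbb P$, and $S$ is the complement of the zero section in $\mathcal O(p)$.
Let $\eta=c_1(\mathcal O(p))$.

We claim that $\eta^{bQ}=0$.
It suffices to check this on the flag bundle of $\mathcal U$, which is $\mathbb P\times_V\operatorname{Fl}$.
The $p$th power of each graded piece of $\mathcal U$ is the product of $\mathcal O(p)$ with a line bundle from $\operatorname{Fl}$.
So the Chern roots $t_1,\dots,t_b$ of $\mathcal U$ satisfy $t_j^q=\eta+_F\epsilon_j$ with $\epsilon_j^Q=0$.
Taking $Q$th powers gives $t_j^R=\eta^Q$.
Hence $\eta^{bQ}$ is the top Chern class of $\mathcal U^{\oplus R}$.
This bundle has a nowhere vanishing section, which proves the claim.

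By the Gysin sequence, $\eta^{bQ-1}=\iota_!\gamma$ for some $\gamma\in\KK^1(S(\C))$, where $\iota_!$ is integration along the circle.
For $\psi\in\KK^0(M)$, put
\[
\theta(\psi)=\pi_!\,\iota_!(\psi|_S\cdot\gamma).
\]
If $\psi|_S\in\Alg_X(S)$, then Lemma~\ref{lem:alg}(1) gives $\psi|_S=\iota^*\alpha$ with $\alpha\in\Alg_X(\mathbb P)$, and
\begin{equation} \label{eq:theta}
\theta(\psi)=\pi_!(\alpha\,\eta^{bQ-1})\in\Alg_X(V).
\end{equation}
The same holds after base change to any smooth variety over $V$.

The operator $\theta$ is defined fibrewise over $V(\C)$.
By Theorem~\ref{thm:ambi}(2), there is $\tau\in\KK^0(M)$ with $\theta(\psi)=f_!(\psi\tau)$.
We show that $\tau$ is a unit and that $\tau|_S\in\Alg(S)$.

Over a point of $V(\C)$ we have $\KK^0(BC_p)=\kappa[t]/(t^q)$, where $t=c_1(\mathcal O(1))$.
On the fibre $\mathbb P^{bR-1}$ of $\pi$ we have $\eta=t^q$, so
\[
\theta(t^{q-1})=\pi_!(t^{bR-1})=1.
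\]
Thus $t^{q-1}\tau\ne0$ on each fibre, and $\tau$ is a unit.

Next, base change to $S\to V$.
The fibration $f$ acquires a section $\sigma$, which is a $C_p$-covering up to homotopy, and
\[
\theta(\sigma_!1)=f_!\,\sigma_!\,\sigma^*\tau=\tau|_S.
\]
The restriction of $\sigma_!1$ to $S\times_VS$ is the class of a finite \'etale cover.
So $\tau|_S\in\Alg(S)$, by \eqref{eq:theta} with $X=\Spec k$.

It follows that $(\varphi\tau^{-1})|_S\in\Alg_X(S)$.
By \eqref{eq:theta}, the class $f_!\varphi=\theta(\varphi\tau^{-1})$ lies in $\Alg_X(V)$.
This settles the case of groupoids.

In general, suppose that the fibres of $f$ are $m$-finite, and use induction on $m$.
By base change we may assume that $\cW$ is a groupoid.
If $m\le1$, then $\cW'$ is a groupoid and we are done.
Otherwise $\cW'$ is $m$-finite.
Applying Lemma~\ref{lem:wreath}(1) to its components gives a map $g$ from an $(m-1)$-finite space to $\cW'$ such that $\omega=g_!1$ is a unit.
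Both $g$ and $fg$ have $(m-1)$-finite fibres.
By induction $\omega$ is algebraic, and
\[
f_!\varphi=(fg)_!\,g^*(\varphi\omega^{-1})
\]
is $X$-algebraic.
\end{proof}

\begin{cor} \label{cor:P}
Suppose $\mu_N\subset K$, and let $\Lambda=\mu_N^{\otimes h}$.
For every $\pi$-finite space $\cW$ over $BG$ and every $u\in H^h(\cW,\Lambda)$, the class $P(u)\in\KK^0(\ov\cW)$ is algebraic.
\end{cor}

\begin{proof}
It suffices to show that all classes are algebraic when $\cW=(B^h\Lambda)_{hG}$.
The sum of $r$ cup products defines a map over $BG$
\[
g:\bigl((B\mu_N)^{hr}\bigr)_{hG}\to(B^h\Lambda)_{hG}.
\]
The stack associated with the source is the classifying stack of $\mu_N^{hr}$ over $k$.
The algebra $\KK^0((B\mu_N)^{hr})$ is generated by Chern classes of its line bundles, so all classes on the source are algebraic.
For large $r$, the map $g^*$ is injective by Theorem~\ref{thm:fourier}(1).
Its transpose $g_!$ is then surjective, and Theorem~\ref{thm:integration} applies.
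\end{proof}

\section{Point classes}
\label{sec:point}

For a connected $\pi$-finite space $Z$, let $\delta_Z\in\KK^0(Z)$ be the transfer of $1$ from a point.
By the projection formula, $\int_Z\psi\,\delta_Z$ is the value of $\psi$.

\begin{definition}
Let $f:\cT\to\cW$ be a map of $\pi$-finite spaces over $BG$ with connected fibres.
A \emph{point class} for $f$ is a class in $\KK^0(\ov\cT)$ whose restriction to every fibre $Z$ of $\ov\cT\to\ov\cW$ is $\delta_Z$.
\end{definition}

Our maps will arise as follows.
Let $\Lambda$ be a finite $p$-primary $G$-module, and let $c$ be a normalized simplicial $m$-cocycle on $\cW$ with values in $\Lambda$, where $m\ge2$.
The \emph{space of trivializations} $\cW[c]$ is the simplicial set whose simplices are pairs $(\sigma,t)$, where $\sigma$ is a simplex of $\cW$ and $t$ is a normalized cochain on the standard simplex with $dt=\sigma^*c$.
The projection $\cW[c]\to\cW$ is a fibration with fibre $B^{m-1}\Lambda$.
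A map to $\cW$ lifts to $\cW[c]$ exactly when it kills the class of $c$, and $\cW[c]$ carries a tautological cochain $t$ with $dt=c$.

\subsection{Generic vanishing}

\begin{prop} \label{prop:generic}
Let $\cP$ be a groupoid over $BG$, and let $c$ be an $m$-cocycle on $\cP$ as above.
Let $Y$ be a variety that is dense and open in a vector bundle over $\cP_k$.
If $c$ vanishes in $H^m(k(Y),\Lambda)$, then $\cP[c]\to\cP$ has an algebraic point class.
\end{prop}

\begin{proof}
We may assume $\cP=B\Pi$.
The $\Pi$-torsor over $Y$ is open in a $K$-vector space, so it is connected and $\Pi$ is a quotient of the absolute Galois group of $k(Y)$.
The class $c$ vanishes on some larger finite quotient.
Let $\Pi'$ be a Sylow $p$-subgroup of that quotient, and put $\cP'=B\Pi'$.
Then $\Pi'\to\Pi$ is surjective, say with kernel $H$, and $\cP'\to\cP$ lifts to a map $g:\cP'\to\cP[c]$.
By base change, $g_!$ takes point classes to point classes.
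In view of Theorem~\ref{thm:integration}, it suffices to find an algebraic point class for $\cP'\to\cP$.

After shrinking $Y$, the fixed field of $\Pi'$ gives a finite \'etale cover $Y'\to Y$, of degree $e$ prime to $p$, with a lift
\[
s:Y'\to\mathcal Y:=Y\times_{\cP_k}\cP'_k.
\]
The stack $\mathcal Y$ is a gerbe over $Y$ with fibres $BH$, and $s$ is finite \'etale.
The class $s_!1$ restricts to $e\,\delta_{BH}$ on the fibre over each point of $Y(\C)$.
We will extend this class from $\mathcal Y$, which is open in a vector bundle over $\cP'_k$, to $\cP'_k$ itself.

We use Totaro's approximations \cite{Tot}.
Let $U$ be the regular representation of $\Pi'$ over $k$.
Let $U_r\subset U^{\oplus r}$ be the open set where some coordinate has trivial stabilizer, and put $V_r=(U_r\times\Spec K)/\Pi'$.
The complement of $U_r$ has codimension at least $r$.
So the $V_r$ form an increasing sequence of test varieties, and the homotopy colimit of the $V_r(\C)$ is $\ov{\cP'}$.

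The variety $Y_r=\mathcal Y\times_{\cP'_k}V_r$ is open in a vector bundle over $V_r$, and the pullback of $s_!1$ lies in $\Alg(Y_r)$.
By Lemma~\ref{lem:alg}(1), its preimages in $\Alg(V_r)$ form a non-empty finite-dimensional affine space.
These affine spaces form an inverse system satisfying the Mittag-Leffler condition, so their limit is non-empty.
Choose an element of the limit, and let $\varphi\in\KK^0(\ov{\cP'})$ be a class inducing it.

On a fibre $BH$ of $\mathcal Y$, the classes $\varphi$ and $s_!1$ agree on all the approximations $U_r(\C)/H$.
They are therefore equal, since the cohomology groups involved are finite-dimensional and there is no $\lim^1$ term.
As $Y(\C)$ meets every component of $\ov\cP$, it follows that $e^{-1}\varphi$ is a point class.

It remains to see that $\varphi$ is algebraic.
Let $V$ be a test variety for $\cP'$.
Then $V'=V\times_{\cP'_k}V_r$ is open in a vector bundle over $V$, and the pullback of $\varphi$ lies in $\Alg(V')$.
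By Lemma~\ref{lem:alg}(1), it is also the pullback of some $\alpha\in\Alg(V)$.
For large $r$, the bundle $V'(\C)\to V(\C)$ has a continuous section, because its fibres are highly connected.
Hence $\varphi|_V=\alpha$.
\end{proof}

\subsection{Descent}

We now show that a single groupoid is enough to test for point classes.

\begin{prop} \label{prop:descent}
Every $\pi$-finite space $W$ receives a map from a groupoid $\cP$, depending only on $W$, $p$ and $h$, with the following property.
Let $f:\cT\to\cW$ be a map of $\pi$-finite spaces over $BG$ with connected fibres, and let $\cW\to W$ be any map.
If $\cT\times_W\cP\to\cW\times_W\cP$ has an algebraic point class, then so does $f$.
\end{prop}

\begin{proof}
Suppose $W$ is $m$-finite, and use induction on $m$.
If $m\le1$, take $\cP=W$.
Otherwise we may assume that $W$ is connected.
Choose $W'\to W''\to W$ as in Lemma~\ref{lem:wreath}, and let $\cP\to W''$ be the groupoid given by induction.

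Under the hypothesis on $f$, the base change of $f$ to $W''$ has an algebraic point class $\varphi''$.
Let $\varphi'$ be its pullback to $\cT\times_WW'$, and let $g:\cT\times_WW'\to\cT$ be the projection.
The class $g_!\varphi'$ is algebraic by Theorem~\ref{thm:integration}.

Let $Z$ be the fibre of $f$ over a point of $\ov\cW$.
The fibre of $\ov\cT\times_WW''$ over that point is $Z''\times Z$.
Since $\varphi''$ is a point class, the K\"unneth formula gives
\[
\varphi''|_{Z''\times Z}\in 1\otimes\delta_Z+I(Z'')\otimes\KK^*(Z).
\]
By Lemma~\ref{lem:wreath}(2), the restriction of $\varphi'$ to $Z'\times Z$ is exactly $1\otimes\delta_Z$.
Thus $g_!\varphi'$ restricts to $(\int_{Z'}1)\,\delta_Z$.
By Lemma~\ref{lem:wreath}(1), we may divide by the scalar.
\end{proof}

\section{Proof of the Detection Theorem}
\label{sec:detect}

We use the notation of Theorem~\ref{thm:detect}, and work at height $h=n+i-1$.

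\subsection{The universal class}

Let $K_0/k$ be a finite Galois extension that contains $\mu_N$ and splits $A$.
Let $G_0$ be a Sylow $p$-subgroup of $\Gal(K_0/k)$, with fixed field $k_0$.
The space $W=(B^nA^\vee)_{hG_0}$ carries a tautological cocycle $y$ of degree $n$ with values in $A^\vee$.
Let $\cP\to W$ be the groupoid of Proposition~\ref{prop:descent}.

For each component $B\Pi$ of $\cP$, let $U_\Pi$ be the free locus in the regular representation of $\Pi$ over $k_0$.
The group $\Pi$ acts on $K_0$ through $G_0$. Define
\[
Y=\coprod_{\Pi}\,(U_\Pi\times_{k_0}\Spec K_0)/\Pi.
\]
This is a smooth variety, dense and open in a vector bundle over $\cP_{k_0}$.
We regard it as a $k$-variety.
The pullback of $y$ to $\cP$ defines a class in $H^n(Y,A^\vee)$, which we also call $y$.

\subsection{The integral}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Let $L$, $x$ and $X$ be as in the statement.
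Choose a finite Galois extension $K/L$ containing $K_0$ such that $x$ is inflated from $\Gal(K/L)$.
Let $G$ be a Sylow $p$-subgroup of $\Gal(K/L)$.
After changing the embedding of $K_0$ by an automorphism, we may assume that $G$ maps into $G_0$.
The hypotheses persist over $K^G$, and $[K^G:L]$ is prime to $p$.
So we may replace $L$ by $K^G$.

Now $L$ contains $k_0$, and hence $\mu_p$, and $x$ comes from a normalized cocycle on $BG$, also written $x$.
We embed $K$ in $\C$ and apply Sections~\ref{sec:algebraic} and~\ref{sec:point} over the base field $L$.
Consider the spaces
\[
\cW=W\times_{BG_0}BG,\qquad \cT=\cW[x\cup y],\qquad \cG=BG[x].
\]
Since the cocycle $x$ vanishes on the base point of $BG$, their fibres are
\[
\ov\cW=B^nA^\vee,\qquad \ov\cT=B^nA^\vee\times B^h\Lambda,\qquad \ov\cG=B^{i-1}A.
\]

The groupoid $\cW\times_W\cP=\cP\times_{BG_0}BG$ has associated stack $\cP_{k_0}\times_{k_0}L$.
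The variety $Y\times_{k_0}L$ is dense and open in a vector bundle over this stack.
It is a union of components of $Y\times_kL$, so $x\cup y$ vanishes at its generic points.
By Propositions~\ref{prop:generic} and~\ref{prop:descent}, the map $\cT\to\cW$ has an algebraic point class $\varphi$.

Let $a$ and $t$ be the tautological cochains on $\cG$ and $\cT$, so that $da=x$ and $dt=x\cup y$.
Then
\[
u=t-a\cup y
\]
is a cocycle of degree $h$ on $\cG\times_{BG}\cT$ with values in $\Lambda$.
By Corollary~\ref{cor:P}, the class $P(u)\varphi$ is algebraic.

The class $x$ vanishes on every test variety for $\cG\times_{BG}\cT$.
So $X$ has a point over the function field of each of them, and $P(u)\varphi$ is $X$-algebraic by Lemma~\ref{lem:alg}(2).
Applying Theorem~\ref{thm:integration} to the map to $BG$, we obtain
\begin{equation} \label{eq:integral}
\int_{\ov\cG\times\ov\cT}P(u)\varphi\ \in\ \Alg_X(\Spec L).
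\end{equation}

We now evaluate this integral.
On $\ov\cG\times\ov\cT$, the cochains $a$, $y$ and $t$ are the fundamental cocycles of the three factors, and $P(u)=P(-a\cup y)P(t)$.
Integrating over the first and last factors, we find that \eqref{eq:integral} equals $\int_{B^nA^\vee}Ds$, where
\[
D=\int_{B^{i-1}A}P(-a\cup y),\qquad s=\int_{B^h\Lambda}P(t)\varphi.
\]
Since $\varphi$ is a point class, $s(0)=P(0)=1$.
By Lemma~\ref{lem:inversion}, the integral is non-zero.
Hence $\Alg_X(\Spec L)\ne0$, and Lemma~\ref{lem:alg}(3) gives a closed point of $X$ of degree prime to $p$.
\end{proof}

\section{Proof of the Classification and Duality Theorems}
\label{sec:class}

In both theorems the data descend to a finitely generated subfield of $k$, and it suffices to construct $Y$ over that subfield.
The sources and targets of our maps commute with filtered unions of fields $L$.
So we may assume that $k$ and $L$ are finitely generated, and then $L$ can be embedded in $\C$.

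We will use the following standard fact.

\begin{lemma} \label{lem:witness}
Let $S$ be an $L$-torus, and let $\xi\in H^1(L,S)$ be a non-zero class of $p$-power order.
A smooth projective compactification $X$ of the corresponding torsor has no closed point of degree prime to $p$.
\end{lemma}

\begin{proof}
A zero-cycle on a smooth projective variety can be moved into any dense open subset.
So if $X$ had such a point, the torsor would have one too.
Restriction and corestriction would then give $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Let $K/k$ be the splitting field of $T$.
Every group $H^1(L,T)$ is killed by $[K:k]$.
Fix a prime $p$ dividing $[K:k]$, and let $N$ be the largest power of $p$ that divides it.
The Kummer sequence gives a map
\[
\partial_p:H^1(L,T)\to H^2(L,T[N]),
\]
whose kernel is the prime-to-$p$ part of $H^1(L,T)$, for every $L$.
Apply Theorem~\ref{thm:detect} to $A=T[N]$, $i=2$ and $n=d-2$, and call the result $(Y_p,y_p)$.

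Let $\xi\in H^1(L,T)$ be non-zero of $p$-power order, and let $X$ be as in Lemma~\ref{lem:witness}.
If $\partial_p\xi$ vanishes over an extension of $L$, then so does $\xi$, and $X$ acquires a point.
Moreover,
\[
\dim X=\dim T<2^{d-1}-1\le p^h-1.
\]
Theorem~\ref{thm:detect} now shows that $\partial_p\xi\cup y_p\ne0$ in $H^d(L(Y_p),\mu_N^{\otimes(d-1)})$.
By the norm residue theorem \cite{Voe}, this group injects into $H^d(L(Y_p),\Q/\Z(d-1))$.

We take $Y=\coprod_pY_p$ and define \eqref{eq:main} by $\xi\mapsto(\partial_p\xi\cup y_p)_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Taking disjoint unions, we may assume that $N$ is a power of $p$.
Let $E$ be the \'etale $k$-algebra corresponding to the Galois set $\Hom(A,\mu_N)$, and let $\chi:A_E\to\mu_N$ be the tautological character.
It embeds $A$ in the Weil restriction $R_{E/k}\mathbb G_m$, with quotient a torus $S$ of dimension $|A|$.
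By Hilbert's Theorem 90, for every $L$ we have an exact sequence
\[
0\to H^1(L,S)\xrightarrow{\ \partial\ }H^2(L,A)\xrightarrow{\ \chi_*\ }\Br(E\otimes_kL).
\]

Let $Y_1=\mathbb G_{m,E}^n$, with coordinates $t_1,\dots,t_n$, and put
\[
y_1=\chi\cup(t_1)\cup\dots\cup(t_n)\in H^n(Y_1,A^\vee).
\]
Let $(Y_2,y_2)$ be given by Theorem~\ref{thm:detect} with $i=2$.
We take $Y=Y_1\sqcup Y_2$ and $y=(y_1,y_2)$.

Let $x\in H^2(L,A)$ be non-zero.
If $\chi_*x\ne0$, then $x\cup y_1$ is non-zero over $L(Y_1)$, because its iterated residue is $\pm\chi_*x$.
Otherwise $x=\partial\xi$ for a non-zero class $\xi$ of $p$-power order, and $\xi$ vanishes over every field over which $x$ does.
The variety $X$ of Lemma~\ref{lem:witness} has dimension $|A|<p^{n+1}-1$.
So $x\cup y_2$ is non-zero over $L(Y_2)$ by Theorem~\ref{thm:detect}.
\end{proof}

\section{Revisiting tori that are not retract rational}
\label{sec:examples}

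\subsection{Scavia's torus}

Let $G$ be a Sylow $2$-subgroup of the Suzuki group $\operatorname{Sz}(8)$, let $V$ be a faithful rational representation of $G$, and let $k=\Q(V)^G$.
Scavia \cite{Sca} constructs a $k$-torus $T_0$ of dimension $4033$ with $\CH^2(BT_0)_{\mathrm{tors}}\ne0$.
Let $T$ be its dual, with character lattice $M$.

By Theorem~\ref{thm:BM}, there is a non-trivial $T$-torsor $\xi$ that pairs trivially with every $T_0$-torsor over every extension $F/k$.
Its Brauer invariants $\xi\cup\chi$, for $\chi\in H^1(F,M)$, vanish as well.
Indeed, they are the residues of the pairings with $\chi\cup(t)\in H^1(F(t),T_0)$.
Since $2^{12}>4034$, Theorem~\ref{thm:class} provides an invariant of degree $13$ that detects $\xi$, and that classifies the torsors of $T$ over all extensions of $k$.

\subsection{$R$-equivalence}

Brauer equivalence on a torus can be strictly coarser than $R$-equivalence \cite{CTS}.
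Cohomology of higher degree recovers $R$-equivalence exactly.

\begin{cor}
Let $T$ be a torus over a field $k$ of characteristic zero, with a smooth compactification $T^c$.
There exist an integer $d$, a smooth $k$-variety $Y$ and a class $\alpha\in H^d(T^c\times Y,\Q/\Z(d-1))$ with the following property.
For every $L/k$, two points $t,t'\in T(L)$ are $R$-equivalent if and only if $\alpha(t)=\alpha(t')$ in $H^d(L(Y),\Q/\Z(d-1))$.
\end{cor}

\begin{proof}
Take a flasque resolution $1\to S\to Q\to T\to1$.
By \cite{CTS}, the torsor $Q\to T$ extends to a class $\xi\in H^1(T^c,S)$, and evaluation of $\xi$ induces a bijection $T(L)/R\cong H^1(L,S)$ for every $L$.
Apply the construction of Theorem~\ref{thm:class} to $S$, and put $\alpha=(\partial_p\xi\cup y_p)_p$.
\end{proof}

\subsection{What remains open}

Unlike \cite{DS}, we do not describe the image of the embedding \eqref{eq:main}.
We do not know whether $d$ can be bounded independently of $T$; by Theorem~\ref{thm:BM}, this question concerns only the prime $2$.
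We also do not know whether Theorem~\ref{thm:dual} holds for $H^i$ when $i\ge3$.
By Theorem~\ref{thm:detect}, a $p$-primary class of any degree is detected as soon as one smooth projective variety without points of degree prime to $p$ acquires a point over all of its splitting fields.
For $i\ge3$, the construction of Demarche and Florence \cite{DF} gives a countable family of splitting varieties, which is not enough for our argument.

\end{document}
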